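\documentclass[a4paper,11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathsf{OPT}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{A fully polynomial approximation scheme for\\ integer programs with few constraints\\ under resource augmentation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an integer program with $m$ equations, lower and upper bounds on the variables, and a rational constraint matrix whose largest absolute entry is $\Delta$. Brinkop, Chen, Chen, Jansen and Zhang showed how to find an integer point that costs no more than the optimum and violates each equation by at most $\eps\Delta$. Their algorithm takes $2^{(m/\eps)^{\OO(m)}}\cdot\poly(|I|)$ time, where $|I|$ is the input length.

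We obtain the same guarantee deterministically in time
\[
2^{\OO(m\log^2 m)}\cdot(1/\eps)^{\OO(m)}\cdot\poly(|I|).
\]
This removes one exponential from the dependence on both parameters. In particular, the running time is polynomial in $1/\eps$ for every fixed $m$. Under the Exponential Time Hypothesis, the exponent of $1/\eps$ is optimal up to a constant factor, and the exponent $m\log^2m$ is optimal up to a factor $\OO(\log m)$.
\end{abstract}

\section{Introduction}

We study integer programs (IPs) of the form
\begin{equation}\label{ip}
\min\{wx : Hx=b,\ \ell\le x\le u,\ x\in\Z^n\},
\end{equation}
with $H\in\Q^{m\times n}$, $b\in\Q^m$, $w\in\Q^n$ and $\ell,u\in\Z^n$. All numbers are written in binary. Let $\Delta$ be the largest absolute entry of $H$, let $|I|$ be the input length, and let $\OPT$ be the optimal value, which is $+\infty$ for an infeasible program.

For integral $H$ and fixed $m$, pseudo-polynomial algorithms go back to Papadimitriou~\cite{Pap}. Eisenbrand and Weismantel~\cite{EW} solve~\eqref{ip} in time $(m\Delta)^{\OO(m^2)}\cdot\poly(|I|)$. Chen, Mao and Zhang~\cite{CMZopt} recently brought the exponent of $\Delta$ arbitrarily close to $2m$ for each fixed $m$. Some dependence on $\Delta$ must remain unless P${}={}$NP, because one equation already expresses Subset Sum.

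\emph{Resource augmentation} avoids this dependence by permitting a small violation of the equations. Brinkop, Chen, Chen, Jansen and Zhang~\cite[Theorem~1]{BCCJZ} compute an integer point within the bounds that has cost at most $\OPT$ and violation at most $\eps\Delta$, in time $2^{(m/\eps)^{\OO(m)}}\cdot\poly(|I|)$. They solve a mixed IP with $(m/\eps)^{\OO(m)}$ integer variables, one for each class of similar columns. Even with Luo's singly exponential algorithm for mixed IPs~\cite{Luo}, the resulting bound is exponential in $1/\eps$ for $m=1$ and doubly exponential in $m$.

The exact algorithms do not become approximation schemes merely by rounding $H$. For a large integer $M$, minimize $x_1+x_2$ subject to
\[
x_1-\Bigl(1-\frac1{2M}\Bigr)x_2=\frac12,\qquad 0\le x_1,x_2\le M .
\]
The point $(M,M)$ is feasible. Once the second coefficient is rounded to $-1$, every integer point has violation at least $1/2$. Proximity fails as well. The LP optimum is $(1/2,0)$, but every integer point with violation at most $1/4$ has $x_2\ge M/2$.

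\subsection{Our contribution}

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given IP~\eqref{ip} and a rational $0<\eps\le1/2$, runs in time
\[
2^{\OO(m\log^2m)}\cdot(1/\eps)^{\OO(m)}\cdot\poly(|I|)
\]
and either correctly reports that~\eqref{ip} is infeasible, or returns $\tilde x\in\Z^n$ with
\[
\ell\le\tilde x\le u,\qquad \|H\tilde x-b\|_\infty\le\eps\Delta,\qquad w\tilde x\le\OPT .
\]
The degree of the polynomial is an absolute constant.
\end{theorem}

The hypotheses and the guarantee are those of~\cite[Theorem~1]{BCCJZ}. The result extends to inequalities.

\begin{corollary}\label{cor:ineq}
Theorem~\ref{thm:main} also holds for constraints $b^-\le Hx\le b^+$, with each inequality violated by at most $\eps\Delta$.
\end{corollary}

For example, multidimensional knapsack in fixed dimension, with item multiplicities in binary, has a fully polynomial scheme that attains the optimal profit and exceeds each capacity by at most $\eps$ times the largest item weight.

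Known hardness results leave little room for further improvement.

\begin{proposition}\label{prop:lower}
Assume the Exponential Time Hypothesis (ETH), and consider algorithms with the guarantee of Theorem~\ref{thm:main}.
\begin{enumerate}
\item[(i)] There is a constant $c>0$ such that, for every fixed $m$, none runs in time $(1/\eps)^{cm}\cdot\poly(|I|)$.
\item[(ii)] For $\eps=1/2$, none runs in time $2^{o(m\log m)}\cdot\poly(|I|)$.
\end{enumerate}
\end{proposition}

The natural target is therefore $(m/\eps)^{\OO(m)}\cdot\poly(|I|)$. Theorem~\ref{thm:main} attains it whenever $\eps\le m^{-\log m}$. For larger $\eps$ we miss it by a factor $\OO(\log m)$ in the exponent.

For integral $H$ and $b$, the choice $\eps=1/(2\Delta)$ gives an exact algorithm with running time $2^{\OO(m\log^2m)}\Delta^{\OO(m)}\cdot\poly(|I|)$. Thus the theorem is incompatible with the ILP Hypothesis of~\cite{RW}, which postulates an essentially quadratic exponent for constant $\Delta$.

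\subsection{Technical overview}

The algorithm explores a search tree. At each node, some variables are \emph{tabulated}: a dynamic program has listed their useful assignments. The other variables are \emph{free} and are relaxed to real values. The room that the free variables have in this relaxation defines a norm on the space of columns. Variables whose columns are long in this norm can change by only a few units in total, so we can tabulate them. If two entries of the table are far apart in the norm, we split the table and branch.

Eventually all free columns are short and all table entries are close together. We then try to round, using a reserve of cheap variables to repair the error. If this fails, the reason is arithmetic. Either a lattice associated with the free variables can be made smaller, or there is a new integer linear form with few possible values. In the second case we guess its value and add an equation. These forms lie close to the row space of $H$, so fewer than $6m$ of them occur on any branch. They account for long moves such as the one in the example above.

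The main difficulty is the number of splits. Tabulating variables spreads the table out again, so earlier splits may have to be repeated. Paying for this in all directions every time would put $m^2$ in the exponent. We therefore examine $\OO(\log m)$ thresholds for a column to count as long. At one of them, the number of directions in which the table spreads is at most twice the number of directions in which the convex hull of the free columns shrinks. Two volume estimates then bound the whole tree.

\subsubsection{Comparison to the closest prior works}

Our overall scheme is closest to the exact algorithms of Chen, Mao and Zhang~\cite{CMZfeas,CMZopt}. They repair rounding errors with a reserve of items, in coordinates given by a generalized arithmetic progression. In~\cite{CMZopt} they select the reserve by LP prices, and they recurse on a smaller hull of items, a proper sublattice, or an additional thin integer coordinate. Our norm plays the role of their Macbeath regions. Their analysis concerns integral columns in fixed dimension, and the optimization algorithm starts with a proximity reduction to binary variables. Here the columns are arbitrary, proximity is unavailable, and the dependence on $m$ has to be controlled. We use no theorem from those papers.

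Several other ingredients are classical. Branching on a flat integer form is due to Lenstra~\cite{Len}. The counting of subset sums is in the style of Eisenbrand and Shmonin~\cite{ES}. The choice of threshold is a ball-growing argument, as in~\cite{Awe}. As in~\cite{BCCJZ}, the last rounding step starts from an LP vertex.

\subsection{Related work}

Rohwedder and W\k{e}grzycki~\cite{RW} solve~\eqref{ip} for integral $H$ in time $(nm\Delta)^{\OO(m)}\cdot\poly(|I|)$. Without upper bounds, time $(m\Delta)^{\OO(m)}\cdot\poly(|I|)$ suffices~\cite{EW,JR}. For binary variables, a dynamic program on rounded columns gives the guarantee of Theorem~\ref{thm:main} in time $(n/\eps)^{\OO(m)}\cdot\poly(|I|)$, which is not a fixed-parameter bound. Additive schemes for load balancing were developed by Buchem, Rohwedder, Vredeveld and Wiese~\cite{BRVW}. The paper~\cite{BCCJZ} also gives schemes for $n$-fold IPs, which we do not treat here.

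\subsection{Preliminaries}

\noindent\textbf{Notation.} Logarithms have base $2$. Linear forms are row vectors. For a matrix $A$, we write $a_j$ for column $j$ and $A_J$ for the submatrix with column set $J$. Vectors on a subset of $[n]$ are padded with zeros when necessary. Absolute values and inequalities of vectors are taken coordinatewise, as is the rounding $\lfloor\cdot\rceil$ to a nearest integer. \emph{Symmetric} means symmetric about the origin. A symmetric convex body $Y$ is the unit ball of a norm $\|\cdot\|_Y$, and $h_Y(\xi)=\max_{y\in Y}\xi y$ is its support function. Polytopes are given as linear images of explicit rational polytopes.

We use the following known results. The first is applied within the linear span of the polytope.

\begin{lemma}[Barycentric spanners, Awerbuch and Kleinberg~\cite{AK}]\label{lem:spanner}
Given a symmetric polytope of dimension $s$, one can find in polynomial time $s$ of its points such that every point of the polytope is a linear combination of them with coefficients in $[-2,2]$.
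\end{lemma}

\begin{theorem}[Micciancio and Voulgaris~\cite{MV}]\label{thm:cvp}
The Euclidean closest vector problem for rational lattices of rank $s$ can be solved deterministically in time $2^{\OO(s)}$ times a polynomial in the input length.
\end{theorem}

\begin{theorem}[H\aa stad~\cite{Has}]\label{thm:hastad}
For a full-rank lattice $\Lambda\subseteq\R^s$ and $y\notin\Lambda$, there is a nonzero vector $v$ in the dual lattice such that
$\dist(vy,\Z)\ge\|v\|_2\dist_2(y,\Lambda)/(6s^2+1)$.
\end{theorem}

Together they give the following alternative.

\begin{lemma}\label{lem:alt}
Let $Y\subseteq\R^s$ be a full-dimensional symmetric polytope and let $y_0\in\Q^s$. In time $2^{\OO(s)}$ times a polynomial in the input length, we can either find an integer point in $y_0+Y$, or conclude that some $\lambda\in\Z^s$ satisfies $h_Y(\lambda)\le7s^4$ and $\dist(\lambda y_0,\Z)\ge1/4$.
\end{lemma}

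\begin{proof}
The case $s=0$ is trivial. Let the columns of $M$ be the points given by Lemma~\ref{lem:spanner}. Then $Y\subseteq M[-2,2]^s$, and $Mq\in Y$ whenever $\|q\|_1\le1$. Find the point of the lattice $M^{-1}\Z^s$ closest to $M^{-1}y_0$. If its distance is at most $1/s$, it gives an integer point in $y_0+Y$.

Otherwise Theorem~\ref{thm:hastad} provides a nonzero $\lambda'\in\Z^s$ with $\gamma:=\dist(\lambda'y_0,\Z)\ge\|\lambda'M\|_2/(7s^3)$. Hence $h_Y(\lambda')\le2\|\lambda'M\|_1\le14s^4\gamma$. Since $\gamma\lfloor1/(2\gamma)\rfloor\in[1/4,1/2]$, the vector $\lambda=\lfloor1/(2\gamma)\rfloor\lambda'$ has both properties.
\end{proof}

\section{The approximation scheme - Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Parameters and the decision problem}

The case $\Delta=0$ is trivial. By scaling and by eliminating fixed variables, we may assume that $\Delta=1$, that $w$ is integral, and that $\ell_j<u_j$ for all $j$.

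Let $c_0$ be a sufficiently large absolute constant. Let $X$ be the least power of two that satisfies $X\ge1/\eps$, $\log X\ge c_0$ and $X\ge(m\log X)^{20}$. Set
\begin{gather*}
p=m\log X,\qquad \delta=X^{-2},\qquad \kappa=2\lceil\log(7m)\rceil+2,\\
\eta_i=X^{-8}p^{-15i}\quad(0\le i\le\kappa),\qquad L=X/\eta_\kappa,\qquad \rho=X^4L .
\end{gather*}
We have $X\ge p^{20}$ and $m\log(2m)\le p$. In estimates expressed in these parameters, the hidden constants do not depend on $c_0$. We may therefore bound $\OO(p^a)$ by $p^{a+1}$, and we do so without comment.

Note that $\log X=\OO(\log(m/\eps))$ and $\log(2m)\log\log X\le\log^2(2m)+(\log\log X)^2$. It follows that
\begin{equation}\label{eq:rho}
\log\rho=\OO\bigl(\log X+\log(2m)\log p\bigr)=\OO\bigl(\log(1/\eps)+\log^2m\bigr).
\end{equation}

\begin{proposition}\label{prop:decision}
Given $T\in\Z$, in time $\rho^{\OO(m)}\cdot\poly(|I|)$ we can either find an integer point $\tilde x\in[\ell,u]$ with $\|H\tilde x-b\|_\infty\le2\delta$ and $w\tilde x\le T$, or conclude that no integer point $z\in[\ell,u]$ has $\|Hz-b\|_\infty\le\delta/4$ and $wz\le T$.
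\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:ineq}]
If no point is found for $T=\max_{x\in[\ell,u]}wx$, then the IP is infeasible. Otherwise binary search yields an integer $T$ such that a point $\tilde x$ is found for $T$ and none is found for $T-1$. Then $w\tilde x\le T\le\OPT$. The violation is at most $2\delta\le\eps$, and~\eqref{eq:rho} gives the running time.

For constraints $b^-\le Hx\le b^+$, take $b=b^-$. For each row $i$, add an integer variable with cost $0$, range $[0,\lfloor4(b_i^+-b_i^-)/\delta\rfloor]$, coefficient $-\delta/4$ in row $i$, and coefficient $0$ elsewhere. Every feasible $x$ extends to a point that violates the new equations by at most $\delta/4$. Conversely, violation $2\delta$ in the new equations means violation at most $2\delta$ in the inequalities. So the same argument applies.
\end{proof}

The rest of this section proves Proposition~\ref{prop:decision}. One lemma is deferred to Section~\ref{sec:round}.

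\subsection{Nodes and their geometry}

A \emph{node} of the search tree consists of the following data.
\begin{itemize}
\item A system $Gx=\beta$ of $k$ additional equations. Here $G=UV$ and $\beta\in U\Z^k$, where $V$ is integral and $U$ is lower triangular with unit diagonal. We put $A=\binom HG$, $D=m+k$ and $B=[-1,1]^D$.
\item A partition of $[n]$ into the \emph{tabulated} variables $N$ and the \emph{free} variables $W$.
\item A finite \emph{table} $\TT$ of integer points of $[\ell_N,u_N]$.
\end{itemize}
At the root, $k=0$, $N=\emptyset$, and $\TT$ contains the empty assignment. Looking at the first coordinate in which two points differ shows that
\begin{equation}\label{eq:gap}
\text{distinct points of $U\Z^k$ have $\ell_\infty$-distance at least $1$.}
\end{equation}
The \emph{relaxation} of a node is the polytope
\[
K=\{x\in[\ell,u] : x_N\in\conv\TT,\ \|Hx-b\|_\infty\le\delta,\ Gx=\beta,\ wx\le T\}.
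\]
Every node is \emph{cleaned} when it is created. We keep an entry $o\in\TT$ only if
\begin{equation}\label{eq:clean}
x_N=o\ \text{ for some }x\in K,\qquad\text{and}\qquad \beta-G_No\in G_W\Z^W .
\end{equation}
Deleting other entries does not affect these conditions for $o$. Afterwards we discard the node unless some $x\in K$ has $\|Hx-b\|_\infty\le\delta/2$. From now on, a node is a cleaned node that was not discarded.

All nodes will satisfy the invariants
\begin{equation}\label{eq:inv}
D\le7m,\qquad \|a_j\|_\infty\le X^3\ \ (j\in[n]),\qquad \|o-o'\|_1\le p^3L\ \ (o,o'\in\TT).
\end{equation}
They hold at the root. Lemmas~\ref{lem:rows} and~\ref{lem:tabs} derive them for any node whose proper ancestors satisfy them.

For $x\in K$ and $j\in W$, let $r_j(x)=\min\{x_j-\ell_j,u_j-x_j\}$. Define
\begin{gather*}
S=\{d\in\R^W : |d|\le r(x)\text{ for some }x\in K\},\\
R^+=A_WS+\delta B,\qquad R=R^+\cap\rho B .
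\end{gather*}
The condition $|d|\le r(x)$ is linear in $(x,d)$, so these three sets are symmetric polytopes. Moreover $\delta B\subseteq R$. The set $S$ is closed under changing signs of coordinates and under setting coordinates to zero. For $x,x'\in K$, the midpoint of $x$ and $x'$ shows that
\begin{equation}\label{eq:mid}
\tfrac12(x-x')_W\in S .
\end{equation}

\begin{lemma}\label{lem:prox}
For $x,x'\in K$ we have $\sum_{j\in W}\|a_j\|_{R^+}|x_j-x'_j|\le2D$. For $o,o'\in\TT$ we have $\|A_N(o-o')\|_R\le2$.
\end{lemma}

\begin{proof}
By Auerbach's lemma there are linear forms $f_1,\dots,f_D$ with $h_{R^+}(f_i)=1$ such that $\|y\|_{R^+}\le\sum_i|f_iy|$ for all $y$. For $d\in S$, a suitable change of signs gives $\sum_j|f_ia_j||d_j|\le1$. Sum over $i$ and apply~\eqref{eq:mid}.

For the second claim, extend $o,o'$ to points $x,x'\in K$ by~\eqref{eq:clean}. Then $A_N(o-o')=A(x-x')-A_W(x-x')_W\in2R^+$. By~\eqref{eq:inv}, this vector also lies in $\rho B$.
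\end{proof}

The next lemma describes how variables are moved from $W$ to $N$.

\begin{lemma}\label{lem:dp}
Let $N'\subseteq W$ satisfy $\|(x-x')_{N'}\|_1\le L$ for all $x,x'\in K$. In time $\rho^{\OO(m)}\cdot\poly(|\TT|,|I|)$ we can compute a table $\TT'\subseteq\TT\times\Z^{N'}$ with the following properties.
\begin{enumerate}
\item[(i)] The images $Ao$, $o\in\TT'$, lie in distinct cells of the grid with side length $X^{-3}$.
\item[(ii)] For each integer point $z\in K$ with $z_N\in\TT$, some $o\in\TT'$ satisfies $wo\le wz_{N\cup N'}$ and $\|Ao-Az_{N\cup N'}\|_\infty\le2X^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $x\in K$ and put $\bar o=\lfloor x_{N'}\rceil$. Every integer point $z\in K$ has $\|z_{N'}-\bar o\|_1\le2\|(z-x)_{N'}\|_1\le2L$. Round the entries of $A_{N'}$ down to multiples of $X^{-3}/(4L)$.

Process the variables of $N'$ one at a time, allowing assignments within the bounds whose deviation from $\bar o$ has $\ell_1$-norm at most $2L$. A state consists of this norm and the image of the deviation under the rounded matrix. There are $\rho^{\OO(m)}$ states, and we keep a cheapest assignment for each. Two assignments with the same final state have true images at distance at most $X^{-3}$.

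Combine the resulting assignments with all entries of $\TT$, and keep a cheapest combination in each grid cell. This adds an error of at most $X^{-3}$.
\end{proof}

To \emph{tabulate} $N'$ means to move it from $W$ to $N$ and to replace $\TT$ by $\TT'$.

\subsection{The algorithm}

At each node we execute the first of the following three steps that applies.

\paragraph*{Step 1: Tabulate long columns.}
This step applies if $\|a_j\|_R>\eta_0$ for some $j\in W$.

Choose $j_1,j_2,\ldots\in W$ greedily, so that $a_{j_t}$ has the largest $R$-distance from the span of $a_{j_1},\dots,a_{j_{t-1}}$. These distances are nonincreasing, and at most $D$ of them are positive. Let $\nu_i$ be the number of distances that exceed $\eta_i$. Then $1\le\nu_0\le\dots\le\nu_\kappa\le D$. Every free column is within $R$-distance $\eta_i$ of the span of the first $\nu_i$ chosen columns.

Since $2^{\kappa/2}>D$, there is an even $i\le\kappa-2$ with
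\begin{equation}\label{eq:double}
\nu_{i+2}\le2\nu_i .
\end{equation}
Fix such an $i$, and call $\nu_i$ the \emph{rank} of the step. Let $N'=\{j\in W:\|a_j\|_R>\eta_{i+1}\}$. As $X^3/\rho\le\eta_\kappa$, the $R$-norm and the $R^+$-norm agree on these columns. By Lemma~\ref{lem:prox},
\begin{equation}\label{eq:long}
\|(x-x')_{N'}\|_1\le2D/\eta_{i+1}\le L\qquad(x,x'\in K).
\end{equation}
Create one child by tabulating $N'$.

\paragraph*{Step 2: Split the table.}
This step applies if $\|A_N(o-o')\|_R>p^{-6}$ for some $o,o'\in\TT$.

Find by linear programming a form $\xi$ with $h_R(\xi)=1$ and $\xi A_N(o-o')>p^{-6}$. By Lemma~\ref{lem:prox}, the values of $\xi A_N$ on $\TT$ lie in an interval of length $2$. Divide it into $2p^9$ intervals of length $p^{-9}$. Create one child for each of them, with the corresponding part of the table.

\paragraph*{Step 3: Round, or find an arithmetic obstruction.}
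In the remaining case we use the following lemma, which is proved in Section~\ref{sec:round}.

\begin{lemma}\label{lem:round}
Consider a node that satisfies~\eqref{eq:inv} and to which neither Step 1 nor Step 2 applies. In time $X^{\OO(m)}\cdot\poly(|\TT|,|I|)$ we can compute a set $F\subseteq W$ with
\begin{equation}\label{eq:short}
\|(x-x')_{W\setminus F}\|_1\le X^7\qquad(x,x'\in K)
\end{equation}
and reach one of three outcomes.
\begin{enumerate}
\item[(a)] We find an integer point $\tilde x\in[\ell,u]$ with $\|H\tilde x-b\|_\infty\le2\delta$ and $w\tilde x\le T$.
\item[(b)] We find that $G_F\Z^F\ne G_W\Z^W$.
\item[(c)] We find $\xi=(\xi_H,\xi_G)\in X^{-6}\Z^D$ with $\|\xi\|_1\le X^3/2$ such that $v=\lfloor\xi A\rceil$ and $g=v-\xi_GG$ satisfy:
\begin{enumerate}
\item[(c1)] $|v_j-\xi a_j|\le X^{-2}$ for all $j\in F$;
\item[(c2)] $|v(x-x')|\le\rho$ for all $x,x'\in K$;
\item[(c3)] there is no $\mu\in\R^k$ with $\|\mu\|_\infty\le X$ and $g_F=\mu G_F$.
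\end{enumerate}
\end{enumerate}
\end{lemma}

In outcome (a) we return $\tilde x$ and stop. In outcome (b) we create one child by tabulating $W\setminus F$. In outcome (c) we also tabulate $W\setminus F$. Then, for each of the at most $\rho+1$ integers $c\in\{vx:x\in K\}$, we create a child with the additional equation
\[
gx=c-\xi_G\beta .
\]
Given $Gx=\beta$, this equation is equivalent to $vx=c$. It appends the row $v$ to $V$ and the row $(-\xi_GU,1)$ to $U$, so the system keeps the required form.

If the tree is exhausted without outcome (a), we give the negative answer in Proposition~\ref{prop:decision}.

\subsection{The size of the search tree}

Fix a path from the root. Along it, $K$ and $W$ only shrink. Hence the body $R$ of a child is contained in that of its parent, after deleting the last coordinate if an equation was added.

\begin{lemma}\label{lem:rows}
Fewer than $6m$ equations are added along the path, and their coefficients have absolute value at most $X^3$.
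\end{lemma}

\begin{proof}
Let $g^i$ be the $i$-th added row, and let $\xi^i$ and $F_i$ be the corresponding data from Lemma~\ref{lem:round}. Since $v-\xi_GG=\xi_HH+(v-\xi A)$, we can write
\[
g^i=\xi^i_HH+e^i,\qquad \|e^i\|_\infty\le\tfrac12,\qquad |e^i_j|\le X^{-2}\ \ (j\in F_i).
\]
This bounds the coefficients. Note also that $F_1\supseteq F_2\supseteq\cdots$.

Suppose that $k=6m$ rows have been added. Consider the lattice of row vectors $\alpha\in\R^k$ for which $\alpha U$ is integral. For these vectors, $\alpha G$ is integral. Choosing the coordinates from last to first shows that the lattice has exactly $X^k$ points in $[0,X)^k$. It also shows that the last nonzero coordinate of any nonzero lattice vector is an integer.

For these $X^k$ points, the vectors $\sum_i\alpha_i\xi^i_H$ lie in $[-kX^4,kX^4]^m$. This cube is covered by $(4mkX^4)^m\le X^{5m}$ cubes of side $1/(2m)$. Two of the vectors fall in the same small cube. Subtracting gives a nonzero lattice vector $\alpha$ with $\|\alpha\|_\infty\le X$ and $\|\sum_i\alpha_i\xi^i_H\|_1\le1/2$.

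Let $t$ be the last index with $\alpha_t\ne0$. For $j\in F_t$, the integer $(\alpha G)_j$ has absolute value at most $1/2+kX\cdot X^{-2}<1$, so it vanishes. Thus $g^t=-\sum_{i<t}(\alpha_i/\alpha_t)g^i$ on $F_t$. As $|\alpha_t|\ge1$, this contradicts (c3).
\end{proof}

Call a finite family of vectors \emph{separated} if the sums of any two different subfamilies have $\ell_\infty$-distance greater than $X^{-6}$.

\begin{lemma}\label{lem:sep}
A separated family in $[-X^3,X^3]^D$, with $D\le7m$, has $\OO(p)$ members.
\end{lemma}

\begin{proof}
For a family of $s$ vectors, counting grid cells of side $X^{-6}$ gives $2^s\le(2sX^9+1)^D$. Hence $s=\OO(m\log X+m\log(2m))=\OO(p)$.
\end{proof}

\begin{lemma}\label{lem:tabs}
Let $\nu$ be the sum of the ranks of the executions of Step 1 on the path. Then $p^\nu\le\rho^{\OO(m)}$. The path contains $\OO(p^2)$ tabulations, and all its nodes satisfy~\eqref{eq:inv}.
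\end{lemma}

\begin{proof}
We follow the $D$-dimensional volume of
\[
C=\conv\bigl(\{0\}\cup\{\pm a_j:j\in W\}\bigr)+\eta_\kappa\delta B .
\]
It is at most $4^m$ at the root and never less than $\rho^{-7m}$. Splits and tabulations do not increase it. An added equation multiplies it by at most $2X^3+2\le\rho$. To prove the first claim, we show that Step 1 with rank $\nu_i$ divides it by at least $p^{\nu_i}$.

Let $C'$ be the body of the child, and let $C$ and $R$ belong to the parent. Then $C'\subseteq C$ and $C'\subseteq2\eta_{i+1}R$. Consider the sets
\[
\Bigl(1-\frac1{2D}\Bigr)C'+p^{-4}\sum_{t=1}^{\nu_i}z_ta_{j_t},\qquad z\in\{0,\dots,2p-1\}^{\nu_i}.
\]
They lie in $C$ by convexity, because $p^{-4}\sum_tz_t\le1/(2D)$. For two different vectors $z$, look at the last coordinate in which they differ. The greedy choice shows that the two translation vectors have $R$-distance greater than $p^{-4}\eta_i\ge4\eta_{i+1}$. So the sets are disjoint, and
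\[
\vol C\ge\tfrac12(2p)^{\nu_i}\vol C'\ge p^{\nu_i}\vol C'.
\]

By~\eqref{eq:rho} we have $m\log\rho=\OO(p\log p)$. Step 1 is therefore executed at most $\nu=\OO(p)$ times. Outcome (c) occurs fewer than $6m$ times.

Now consider a stretch of the path on which $G$ does not change. For each outcome (b) on it, select a column of $G_W$ outside $G_F\Z^F$. All columns selected later belong to this lattice. Hence the selected columns have distinct subset sums, and by~\eqref{eq:gap} they are separated. Lemma~\ref{lem:sep} allows $\OO(p)$ of them. There are at most $6m$ stretches, so the path has $\OO(p^2)\le p^3$ tabulations.

Finally, each table entry extends to a point in the relaxation of every ancestor. Two entries thus differ by at most $L$ in $\ell_1$-norm on each tabulated set. Together with Lemma~\ref{lem:rows}, this gives~\eqref{eq:inv}.
\end{proof}

\begin{lemma}\label{lem:splits}
If the path contains $\tau$ executions of Step 2, then $p^\tau\le\rho^{\OO(m)}$.
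\end{lemma}

\begin{proof}
This time we follow the volume of the symmetric body
\[
P=\conv\{A_N(o-o'):o,o'\in\TT\}+p^{-9}R .
\]
We always have $\rho^{-1}B\subseteq P\subseteq2\rho B$.

\emph{Splits.} For the form $\xi$ of Step 2, we have $h_P(\xi)>p^{-6}$. The body of a child lies in $P\cap\{y:|\xi y|\le2p^{-9}\}$. By Brunn's theorem, the largest section of $P$ parallel to $\xi y=0$ is the central one. Also, $P$ contains the double cone over this section with apexes at which $\xi y=\pm h_P(\xi)$. Comparing the slab with the double cone shows that the volume is multiplied by at most $2Dp^{-9}/p^{-6}\le1/p$.

\emph{Tabulations.} Suppose that $N'$ is tabulated, and let $A$, $R$ and $P$ belong to the parent. Take two entries $(o,e)$ and $(o',e')$ of the child's table, and put $y=A_{N'}(e-e')$. Both entries extend to points of the parent's relaxation. So $y\in2R^+$ by~\eqref{eq:mid}, and $\|y\|_\infty\le X^3L\le\rho$. Therefore $y\in2R$.

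All these vectors $y$ are within $R$-distance $p^{-13}$ of a common subspace $E$. In Step 1, take for $E$ the span of the first $\nu_{i+2}$ chosen columns. By~\eqref{eq:long}, the distance is at most $2D\eta_{i+2}/\eta_{i+1}\le p^{-13}$. By~\eqref{eq:double}, $\dim E$ is at most twice the rank of the step. In Step 3, take $E=\{0\}$. Here~\eqref{eq:short} gives $\|y\|_R\le X^7\eta_0\le p^{-13}$.

It follows that the convex hull of the vectors $y$ lies in $(E\cap3R)+p^{-13}R$. The usual packing argument within $E$ covers $E\cap3R$ by at most $(1+6p^{13})^{\dim E}\le p^{14\dim E}$ translates of $p^{-13}R$. Moreover $2p^{-13}R\subseteq2p^{-4}P$. So the body of the child, restricted to the old coordinates, is covered by $p^{14\dim E}$ translates of $(1+2p^{-4})P$. If an equation is added, the new coordinate contributes a further factor of at most $4\rho$ to the volume.

\emph{The whole path.} Multiplying these estimates gives
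\[
\rho^{-7m}\le(2\rho)^m\cdot p^{-\tau}\cdot p^{28\nu}\cdot(1+2p^{-4})^{7mp^3}\cdot(4\rho)^{6m}.
\]
The factor $(1+2p^{-4})^{7mp^3}$ is $\OO(1)$, and $p^{28\nu}\le\rho^{\OO(m)}$ by Lemma~\ref{lem:tabs}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:decision}}

\noindent\textbf{Correctness.} A returned point has the required properties by Lemma~\ref{lem:round}. Conversely, suppose that some integer point of $[\ell,u]$ has violation at most $\delta/4$ and cost at most $T$.

For a node reached after $t$ tabulations, call an integer point $z\in K$ a \emph{witness} if
\[
z_N\in\TT\qquad\text{and}\qquad\|Hz-b\|_\infty\le\delta/4+2tX^{-3}.
\]
Since $t\le p^3$, this bound is at most $\delta/2$. A witness therefore survives cleaning and keeps its node from being discarded.

The root has a witness. In a split, a witness passes to one of the children. In a tabulation, we replace its values on $N\cup N'$ by the entry from Lemma~\ref{lem:dp}(ii). The cost does not increase, and $Az$ moves by at most $2X^{-3}$. By~\eqref{eq:gap}, the equations $Gz=\beta$ still hold exactly. The new point lies in the parent's relaxation, so in outcome (c) its value $vz$ is among those tried. In every case some child has a witness. The tree is finite by Lemmas~\ref{lem:tabs} and~\ref{lem:splits}, so outcome (a) must occur.

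\medskip
\noindent\textbf{Running time.} Along any path, the product of the numbers of children is at most
\[
(2p^9)^\tau(\rho+1)^{6m}=\rho^{\OO(m)}.
\]
This also bounds the number of leaves. Paths have length $\OO(p^2)$, so $\rho^{\OO(m)}$ nodes are created, including the discarded ones.

By~\eqref{eq:inv} and Lemma~\ref{lem:dp}(i), a cleaned table has at most $(\rho X^3+2)^D=\rho^{\OO(m)}$ entries. The entries of $G$ and $\beta$ have denominators dividing $X^{6k}$, and all numbers stored at a node have length polynomial in $|I|$ and $\log\rho$. Apart from Lemmas~\ref{lem:dp} and~\ref{lem:round}, the work at a node consists of linear programs and lattice membership tests. Their number and size are $\rho^{\OO(m)}\cdot\poly(|I|)$. The total time is $\rho^{\OO(m)}\cdot\poly(|I|)$.\qed

\section{Rounding with a reserve - Proof of Lemma~\ref{lem:round}}\label{sec:round}

Since Steps 1 and 2 of the algorithm do not apply, we have
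\begin{equation}\label{eq:small}
\|a_j\|_R\le X^{-8}\ \ (j\in W),\qquad \|A_N(o-o')\|_R\le p^{-6}\ \ (o,o'\in\TT).
\end{equation}
The proof has five steps.

\paragraph*{Step A: Price the variables.}
Let $x^\circ$ minimize $wx$ over $K$, and put $\Gamma=T-wx^\circ\ge0$. This point remains optimal if the constraint $wx\le T$ is dropped. LP duality gives multipliers $\pi=(\pi_H,\pi_G)$ with two properties. First, for $\bar w=w-\pi A$, the point $x^\circ$ minimizes $\bar wx$ over $\conv\TT\times[\ell_W,u_W]$. Second, $Hx^\circ$ minimizes $\pi_Hy$ over $b+[-\delta,\delta]^m$. For $x\in K$ we thus have
\[
\Gamma\ge w(x-x^\circ)=\sum_{j\in W}|\bar w_j||x_j-x^\circ_j|+\bar w_N(x-x^\circ)_N+\pi_HH(x-x^\circ),
\]
where all three terms are nonnegative. If $j\in W$ and $\bar w_j\ne0$, then $x^\circ_j\in\{\ell_j,u_j\}$, and so $r_j(x)\le|x_j-x_j^\circ|$. Recall also that some point of $K$ has violation at most $\delta/2$. We obtain
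\begin{equation}\label{eq:price}
\sum_{j\in W}|\bar w_j|\,r_j(x)\le\Gamma\quad(x\in K),\qquad\qquad \delta\|\pi_H\|_1\le2\Gamma .
\end{equation}

Call $j\in W$ \emph{cheap} if $|\bar w_j|\le\Gamma X^{-6}$, and \emph{expensive} otherwise. Then
\begin{equation}\label{eq:expensive}
\sum_{j\text{ expensive}}r_j(x)\le\sum_{j\text{ expensive}}|x_j-x^\circ_j|\le X^6\qquad(x\in K).
\end{equation}
This includes the case $\Gamma=0$, in which both sums vanish. Let $o^\circ$ be an entry of $\TT$ that minimizes $\bar w_No$.

\paragraph*{Step B: Build the reserve.}
We construct $X^4$ sets of cheap variables, called \emph{layers}, one after another. A cheap variable $j$ is \emph{available} while it belongs to fewer than $(u_j-\ell_j)/2$ layers. Each new layer is an inclusion-maximal set of available variables whose columns are separated. By Lemma~\ref{lem:sep}, it has $\OO(p)$ elements, and it can be found greedily in time $2^{\OO(p)}\cdot\poly(|I|)$. Note that $2^p=X^m$.

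Let $t_j$ be the number of layers containing $j$. Then $t_j\le u_j-\ell_j$ and $\sum_jt_j=\OO(p)X^4$. Let $F$ be the set of variables that are still available at the end. A cheap variable outside $F$ has $u_j-\ell_j\le2t_j$. With~\eqref{eq:expensive}, this gives
\begin{equation}\label{eq:outside}
\|d_{W\setminus F}\|_1\le X^6+\OO(p)X^4\le X^7/2\qquad(d\in S).
\end{equation}
So~\eqref{eq:short} follows from~\eqref{eq:mid}. If $G_F\Z^F\ne G_W\Z^W$, we stop with outcome (b). From now on the two lattices are equal.

Choose a maximal set $J\subseteq F$ with separated columns, and let $s=|J|=\OO(p)$. For $j\in F\setminus J$, two different subfamilies of $J\cup\{j\}$ have sums within $X^{-6}$ of each other, and exactly one of them contains $j$. Hence we can compute a matrix $\Phi\in\{0,\pm1\}^{J\times F}$ whose columns satisfy
\begin{equation}\label{eq:phi}
\|a_j-A_J\Phi_j\|_\infty\le X^{-6}\qquad(j\in F).
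\end{equation}
For $j\in J$, the column $\Phi_j$ is a unit vector.

The variables of $F$ were available throughout, so the same argument applies to every layer in place of $J$. Assign $4X^3$ layers to each $j\in J$, using no layer twice. For a layer assigned to $j$, take $c\in\{0,\pm1\}^n$, supported on the layer, with $\|Ac-a_j\|_\infty\le X^{-6}$. We use this layer as a switch. Its setting is the positive part $c^+$ when it is on, and the negative part $c^-$ when it is off.

For $y\in\Z^J$ with $\|y\|_\infty\le2X^3$, turn on exactly $2X^3+y_j$ of the switches of each $j\in J$. Let $\sigma(y)\in\Z^n$ be the sum of all settings. Then
\begin{equation}\label{eq:switch}
0\le\sigma_j(y)\le t_j,\qquad \bigl\|A\bigl(\sigma(y)-\sigma(0)\bigr)-A_Jy\bigr\|_\infty\le2sX^{-3}.
\end{equation}

\paragraph*{Step C: Find a point that is fractional only on $F$ and has room to move.}
Apply Lemma~\ref{lem:spanner} to the polytope $\{(A_Fd_F,\Phi d_F):d\in S\}$. We obtain at most $D+s$ vectors $d^i\in S$, together with points $x^i\in K$ such that $|d^i|\le r(x^i)$. Let $x^*$ be the average of the $x^i$, or any point of $K$ if the polytope is $\{0\}$. Put $r^*=r(x^*)_F$. Since $r$ is concave and $2(D+s)\le p^2$, for every $d\in S$ there is a vector $d'\in\R^F$ with
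\begin{equation}\label{eq:center}
|d'|\le p^2r^*,\qquad A_Fd'=A_Fd_F,\qquad \Phi d'=\Phi d_F .
\end{equation}

Let $S_F=\{d_F:d\in S\}$. By~\eqref{eq:small} and~\eqref{eq:outside}, we have $R^+\subseteq A_FS_F+\delta B+\frac12R^+$. Comparing support functions gives
\begin{equation}\label{eq:carry}
R^+\subseteq2(A_FS_F+\delta B).
\end{equation}

Put $\bar x=\frac34x^\circ+\frac14x^*\in K$, so that $w\bar x\le T-\frac34\Gamma$. Define a point $\check x$ by $\check x_N=o^\circ$ and
\[
\check x_j=\begin{cases}
x_j^\circ&\text{if $j$ is expensive},\\
\ell_j&\text{if $j$ is cheap and $j\notin F$},\\
\ell_j+\bigl(1-\frac{t_j}{u_j-\ell_j}\bigr)(\bar x_j-\ell_j)&\text{if $j\in F$}.
\end{cases}
\]
This point is integral outside $F$. For $j\in F$, the value $\check x_j$ lies in $[\ell_j,u_j-t_j]$, at distance at least $r_j^*/8$ from both ends. For every cheap $j$ we have $|\check x_j-\bar x_j|\le2t_j$. With~\eqref{eq:expensive} and~\eqref{eq:switch}, we get $\|(\bar x-\check x-\sigma(0))_W\|_1\le X^7$. By~\eqref{eq:small},
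\[
\bigl\|A\bigl(\bar x-\check x-\sigma(0)\bigr)\bigr\|_R\le p^{-6}+X^{-1}\le2p^{-6}.
\]
Now~\eqref{eq:carry} and~\eqref{eq:center} give a vector $\hat d\in\R^F$ with $|\hat d|\le4p^{-4}r^*\le r^*/16$ such that $\hat x=\check x+\hat d$ satisfies
\begin{equation}\label{eq:base}
\bigl\|A\bigl(\hat x+\sigma(0)-\bar x\bigr)\bigr\|_\infty\le4p^{-6}\delta .
\end{equation}
We find $\hat d$ by linear programming.

Consider the symmetric polytope
\[
Y=\bigl\{\Phi d+q : d\in\R^F,\ q\in\R^J,\ |d|\le r^*/16,\ \|q\|_\infty\le X^3,\ \|A_Fd+A_Jq\|_\infty\le\delta/16\bigr\}.
\]
It is full-dimensional, as it contains every sufficiently small $q$. Apply Lemma~\ref{lem:alt} to $Y$ and $y_0=\Phi\hat x_F$. Steps D and E treat the two possible results.

\paragraph*{Step D: An integer point gives outcome (a).}
Suppose that we have found an integer point $y=\Phi(\hat x_F+d)+q$, with $d$ and $q$ as in the definition of $Y$. The vector $\hat x_F+d$ lies in the box $\prod_{j\in F}[\ell_j,u_j-t_j]$. Among the points of this box with the same images under $A_F$, $\Phi$ and $\bar w_F$, choose a vertex. It has at most $D+s+1$ fractional coordinates. Round them down, and let $f$ be the vector added by this rounding, so that $\|f\|_1=\OO(p)$. Let $z$ be the resulting integer point, with $z_j=\hat x_j$ outside $F$.

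The vector $y'=y-\Phi z_F=q-\Phi f$ is integral, and $\|y'\|_\infty\le2X^3$. We return
\[
\tilde x=z+\sigma(y').
\]
This is an integer point of $[\ell,u]$ by~\eqref{eq:switch}. We have
\begin{align*}
A(\tilde x-\bar x)={}&A\bigl(\hat x+\sigma(0)-\bar x\bigr)+(A_Fd+A_Jq)+(A_F-A_J\Phi)f\\
&+\bigl(A(\sigma(y')-\sigma(0))-A_Jy'\bigr).
\end{align*}
The four terms are bounded by~\eqref{eq:base}, the definition of $Y$, \eqref{eq:phi} and~\eqref{eq:switch}, respectively. Hence
\[
\|A(\tilde x-\bar x)\|_\infty\le4p^{-6}\delta+\delta/16+\OO(p)X^{-6}+\OO(p)X^{-3}\le\delta/8 .
\]
In particular $\|H\tilde x-b\|_\infty\le2\delta$. By~\eqref{eq:gap}, we also have $G\tilde x=\beta=G\bar x$ exactly.

It remains to bound the cost. We have
\[
w(\tilde x-\bar x)=\bar w(\tilde x-\bar x)+\pi_HH(\tilde x-\bar x).
\]
The second term is at most $\Gamma/4$ by~\eqref{eq:price}. In the first term, the tabulated and the expensive variables contribute at most zero, because $\tilde x$ minimizes their reduced cost. The moves $\hat d$ and $d$ contribute at most $\frac18\sum_{j\in F}|\bar w_j|r^*_j\le\Gamma/8$. Passing to the vertex contributes nothing. The remaining changes are $\check x-\bar x$ on the cheap variables, $f$, and $\sigma(y')$. They involve only cheap variables and have total $\ell_1$-norm $\OO(p)X^4\le X^5$, so they contribute at most $\Gamma/X$. Altogether,
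\[
w\tilde x\le T-\tfrac34\Gamma+\tfrac14\Gamma+\tfrac18\Gamma+\Gamma/X\le T .
\]

\paragraph*{Step E: A dual vector gives outcome (c).}
Otherwise there is a vector $\lambda\in\Z^J$ with $h_Y(\lambda)=\OO(p^4)$ and
\begin{equation}\label{eq:far}
\dist(\lambda\Phi\hat x_F,\Z)\ge1/4 .
\end{equation}
We only need to show that a vector $\xi$ as in (c) exists. There are $X^{\OO(m)}$ candidates, and each can be tested by linear programming.

Dualizing the last constraint in the definition of $Y$ gives $\xi^*\in\R^D$ with
\begin{equation}\label{eq:dual}
\frac1{16}\sum_{j\in F}r_j^*\,|\lambda\Phi_j-\xi^*a_j|+X^3\|\lambda-\xi^*A_J\|_1+\frac\delta{16}\|\xi^*\|_1=h_Y(\lambda)=\OO(p^4).
\end{equation}
Obtain $\xi$ by rounding each coordinate of $\xi^*$ towards zero to a multiple of $X^{-6}$. Then
\[
\|\xi\|_1\le\|\xi^*\|_1=\OO(p^4)X^2\le X^3/2,\qquad |(\xi-\xi^*)a_j|\le DX^{-3}\quad(j\in[n]).
\]

\emph{Property (c1).} For $j\in F$, the bounds~\eqref{eq:phi} and~\eqref{eq:dual} give
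\[
|\lambda\Phi_j-\xi a_j|\le\|\lambda-\xi^*A_J\|_1+X^{-6}\|\xi^*\|_1+DX^{-3}=\OO(p^4)X^{-3}\le X^{-2}.
\]
Since $\lambda\Phi_j$ is an integer, this proves both $v_F=\lambda\Phi$ and (c1).

\emph{Property (c2).} Put $e=v-\xi^*A$, so that $\|e\|_\infty\le1$. For $x,x'\in K$, write
\[
v(x-x')=\xi^*A(x-x')+e_F(x-x')_F+\sum_{j\notin F}e_j(x_j-x'_j).
\]
The first term has absolute value at most $2\delta\|\xi^*\|_1=\OO(p^4)$. Since $e_F=\lambda\Phi-\xi^*A_F$, the second has absolute value at most $2p^2\sum_{j\in F}r_j^*|e_j|=\OO(p^6)$ by~\eqref{eq:mid}, \eqref{eq:center} and~\eqref{eq:dual}. The third has absolute value at most $p^3L+X^7$ by~\eqref{eq:inv} and~\eqref{eq:short}. These bounds sum to at most $\rho$.

\emph{Property (c3).} Suppose that $g_F=\mu G_F$ with $\|\mu\|_\infty\le X$. Then $v_F=\mu'G_F$ for $\mu'=\mu+\xi_G$, and $\|\mu'\|_1=\OO(p^4)X^2$.

By~\eqref{eq:clean}, we have $\beta-G_No^\circ\in G_W\Z^W=G_F\Z^F$. The vectors $\hat x_{W\setminus F}$ and $\sigma(0)$ are integral and supported on $W$. Hence there is a vector $z\in\Z^F$ with
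\[
\beta-G\bigl(\hat x+\sigma(0)\bigr)=G_F(z-\hat x_F).
\]
By~\eqref{eq:base}, this vector has $\ell_\infty$-norm at most $4p^{-6}X^{-2}$. Applying $\mu'$ gives
\[
|\lambda\Phi z-\lambda\Phi\hat x_F|=\OO(p^{-2})<1/4 .
\]
As $\lambda\Phi z$ is an integer, this contradicts~\eqref{eq:far}.

\medskip
\noindent\textbf{Running time.} The layers, the matrix $\Phi$, the switches, the call to Lemma~\ref{lem:alt} and the search for $\xi$ each take time $X^{\OO(m)}\cdot\poly(|\TT|,|I|)$. Everything else is linear programming and a test of equality of two lattices.\qed

\section{Lower bounds - Proof of Proposition~\ref{prop:lower}}

For integral data and $\eps\Delta<1$, any returned point satisfies the equations exactly. So lower bounds for exact feasibility apply.

For (i), we split the numbers of a Subset Sum instance into digits, as Jansen and Rohwedder~\cite{JR} do for their lower bounds. By the sparsification lemma~\cite{IPZ} and the textbook reduction from 3-SAT, ETH provides a constant $c>0$ such that Subset Sum with $t$-bit numbers and target has no $2^{ct}\cdot\poly(|I|)$ algorithm.

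Fix $m$, and write all numbers with $m$ digits in base $\Delta=2^{\lceil t/m\rceil}$. Let $h_{ij}$ and $b_i$ be the $i$-th lowest digits of number $j$ and of the target. The instance is equivalent to the system
\[
\sum_{j=1}^nh_{ij}x_j+y_{i-1}-\Delta y_i=b_i\qquad(1\le i\le m),
\]
with $x\in\{0,1\}^n$, $y_0=y_m=0$, and integer carries $0\le y_i\le n$. For $\eps=1/(2\Delta)$ we have $(1/\eps)^{cm}\le4^{cm}2^{ct}$. An algorithm as in (i) would therefore contradict the choice of $c$.

For (ii), we use a theorem of Knop, Pilipczuk and Wrochna~\cite{KPW}. Under ETH, feasibility of $Hx=b$, $x\in\Z^n_{\ge0}$, with $H\in\{0,1\}^{m\times n}$, $b\in\Z^m_{\ge0}$ and $n,\|b\|_\infty=\OO(m\log m)$, cannot be decided in time $2^{o(m\log m)}$. Adding the upper bounds $u_j=\|b\|_\infty$ preserves feasibility. Now take $\eps=1/2$.\qed

\section{Conclusion}

With additive violation $\eps\Delta$ and no loss in the objective, IPs with $m$ constraints can be solved in time $2^{\OO(m\log^2m)}(1/\eps)^{\OO(m)}\cdot\poly(|I|)$. Under ETH, the exponent of $1/\eps$ has the optimal order.

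We have not determined whether $(m/\eps)^{\OO(m)}\cdot\poly(|I|)$ is possible for all $\eps$. The only source of the extra logarithm is the $\OO(\log m)$ thresholds needed for~\eqref{eq:double}, which make $\rho$ quasi-polynomial in $m$. It would also be interesting to extend the method to the $n$-fold programs of~\cite{BCCJZ}.

\end{document}
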